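\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\epsilon}

\title{\Large\bf Balanced Einstein metrics on compact complex threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We classify the compact balanced Hermitian manifolds of complex dimension three
whose Riemannian metric is Einstein. If the scalar curvature is negative, the
metric is K\"ahler. If it is zero, the restricted holonomy lies in $SU(3)$, and
the non-K\"ahler examples are covered by twisted products of $\mathbb C$ and a
hyper-K\"ahler surface. If it is positive, the non-K\"ahler examples are one
homogeneous metric on $\mathbb{CP}^3$ and two on the flag manifold.
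\\[3mm]
{\bf MS classification:} 53C25; 53C55
\end{abstract}

\section{Introduction}

By a theorem of LeBrun \cite{L}, an Einstein Hermitian metric on a compact complex
surface is K\"ahler, with two exceptions: the Page metric and the
Chen--LeBrun--Weber metric. Both have positive scalar curvature. The proof begins
with the Goldberg--Sachs theorem, which makes such a metric locally conformally
K\"ahler. In higher dimensions this step fails. It is not even known whether a
compact Einstein Hermitian manifold of negative scalar curvature is K\"ahler.

The problem is usually studied for the four basic Gray--Hervella classes of almost
Hermitian manifolds. Strict nearly K\"ahler $6$-manifolds are always Einstein. The
almost K\"ahler case is the Goldberg conjecture, proved by Sekigawa \cite{S} for
non-negative scalar curvature. The locally conformally K\"ahler case was settled by
Derdzi\'nski and Maschler \cite{DM} and by Madani, Moroianu and Pilca \cite{MMP}.
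The remaining class consists of the {\it balanced} manifolds, i.e. the Hermitian
manifolds with co-closed K\"ahler form. Non-K\"ahler ones first occur in complex
dimension three. There Khan, Yang and Zheng \cite{KYZ} have shown that the compact
flat non-K\"ahler examples are covered by the tori of Borisov, Salamon and
Viaclovsky \cite{BSV}, and Zhao and Zheng \cite{ZZ} have classified the compact
balanced threefolds with parallel Bismut torsion. To our knowledge, the Einstein
case has remained open for every sign of the scalar curvature.

In this paper we settle it. Throughout, Einstein means $\Ric=\lambda g$ for the
Levi-Civita connection.

\begin{thm}\label{th1}
Let $(M,g,J)$ be a compact connected balanced Einstein threefold. If $\lambda<0$,
it is K\"ahler. If $\lambda=0$, either it is K\"ahler or its universal cover is a
Riemannian product $\mathbb C\times Y$ with
$$J_{(z,y)}=i\oplus J_{h(z)}.$$
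Here $Y$ is the flat $\mathbb R^4$ or a hyper-K\"ahler $K3$-surface,
$\{J_w\}_{w\in\mathbb{CP}^1}$ is its sphere of parallel complex structures, and
$h$ is a non-constant meromorphic function.
\end{thm}

In particular, a compact Ricci-flat balanced threefold has restricted holonomy in
$SU(3)$.

\begin{thm}\label{th2}
Let $(M,g,J)$ be a compact connected non-K\"ahler balanced Einstein threefold with
$\lambda>0$. Then, up to scaling, it is one of the following:

(i) $\mathbb{CP}^3$ with the $Sp(2)$-invariant Einstein metric of Ziller;

(ii) $SU(3)/T^2$ with an invariant complex structure and the normal metric;

(iii) $SU(3)/T^2$ with an invariant complex structure $J$ and the invariant
K\"ahler--Einstein metric of an invariant complex structure other than $\pm J$.
\end{thm}

The starting point is that the torsion has rank at most one, as observed in the
flat case in \cite{KYZ}. Using the Ricci form of the first canonical Hermitian
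connection \cite{G}, we derive Bochner type formulas for the norm of the torsion.
These contain a term of uncertain sign. To control it we complexify the metric.
Along the null direction singled out by the torsion, the Einstein equation
integrates to a plane curve of degree at most three, and the Riemann--Hurwitz
formula leaves very few possibilities for this curve. The non-balanced case and
higher dimensions are not treated here. The last section shows that all the cases
in the theorems occur.

\section{Preliminaries}

Let $(M,g,J)$ be a compact connected non-K\"ahler balanced threefold with
$\Ric=\lambda g$. Holomorphic coordinates are harmonic for a balanced metric, so $g$
is real-analytic in them \cite{DK}. Let $\nabla$ be the Levi-Civita connection,
$\nabla^0$ its projection to $T^{1,0}M$, and
$R(X,Y,Z,W)=g([\nabla_X,\nabla_Y]Z-\nabla_{[X,Y]}Z,W)$.

Let $Z_1,Z_2,Z_3$ be a local unitary frame of $T^{1,0}M$ with dual frame $\vp^j$. The
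K\"ahler form is $\Omega=\Omega_1+\Omega_2+\Omega_3$, where
$\Omega_j=i\vp^j\wedge\bar\vp^j$. From now on Latin indices run over $1,2,3$ and
Greek ones over $1,2$. Repeated indices are summed unless they label eigenvalues,
and $\ep$ is the permutation symbol. For a function $h$ we write $h_j=Z_jh$ and
$h_{\bar j}=\bar Z_jh$.

Integrability of $J$ means $g(\nabla_{Z_k}Z_i,Z_j)=0$. Put
$a_{kij}=g(\nabla_{\bar Z_k}Z_i,Z_j)=\sigma^{kl}\ep_{lij}$. The balanced condition
$a_{kkj}=0$ says that $\sigma$ is symmetric (cf. \cite{ZhZ}). Contracting
$$R(Z_k,\bar Z_l,Z_i,Z_j)=\nabla^0_ka_{lij}+a_{lkq}a_{qij}$$
gives $\Ric(Z_k,Z_i)=-2a_{lkq}a_{qil}$, which is four times the cofactor matrix of
$\sigma$. Hence $\sigma$ has rank at most one.

Put $f=|\sigma|^2$ and $\ell=\log f$, and fix a component $U$ of $\{f>0\}$. On $U$ we use
frames with $\sigma=aZ_3\otimes Z_3$, so that $f=|a|^2$ and
\begin{equation}\label{1}
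\nabla Z_3=\omega_{33}Z_3+\psi_\beta Z_\beta,\qquad
\nabla Z_\alpha=\omega_{\alpha\beta}Z_\beta-\bar\psi_\alpha Z_3
+a\bar\vp^3\ep_{\alpha\beta}\bar Z_\beta .
\end{equation}
Let $D$ denote the $U(2)\times U(1)$-connection $(\omega_{\alpha\beta},\omega_{33})$ and its
exterior derivative. Then
\begin{equation}\label{2}
D\vp^3=\bar\psi_\alpha\wedge\vp^\alpha,\qquad
D\vp^\beta=(\bar a\ep_{\alpha\beta}\bar\vp^\alpha-\psi_\beta)\wedge\vp^3 .
\end{equation}
Let $\rho=i\,d(\omega_{11}+\omega_{22}+\omega_{33})$ be the Ricci form of $\nabla^0$, and let
$b=Da/a=da/a+\omega_{33}-\omega_{11}-\omega_{22}$. Thus
\begin{equation}\label{3}
b+\bar b=d\ell,\qquad db=2\,d\omega_{33}+i\rho .
\end{equation}
By (\ref{1}) the curvature forms $R_{AB}=R(\cdot,\cdot,Z_A,Z_B)$ satisfy
\begin{equation}\label{4}
\begin{gathered}
R_{12}=a(b\wedge\bar\vp^3+\psi_\alpha\wedge\bar\vp^\alpha),\quad
R_{23}=a\psi_1\wedge\bar\vp^3,\quad R_{31}=a\psi_2\wedge\bar\vp^3,\\
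R_{3\bar\beta}=D\psi_\beta,\quad
R_{3\bar3}=d\omega_{33}+\psi_\beta\wedge\bar\psi_\beta,\quad
\rho=iR_{j\bar j}+2f\Omega_3 .
\end{gathered}
\end{equation}
The first Bianchi identity in $Z_1,Z_2,Z_3$ gives $\psi_\beta(Z_3)=0$ and $b(Z_3)=-\tau$,
where we write
$$\psi_\beta=p_{\alpha\beta}\vp^\alpha+r_{\alpha\beta}\bar\vp^\alpha+s_\beta\bar\vp^3,
\qquad \tau=\tr p .$$
The matrix
$\hat Q_{kl}=-\frac14\ep_{kij}\ep_{lnq}R(\bar Z_i,\bar Z_j,Z_n,Z_q)$ is Hermitian. By
(\ref{4}) this means that $b(\bar Z_\alpha)=s_\alpha$ and that the $2\times2$ matrix
$H=-a\ep r$ is Hermitian. Then $\hat Q={\rm diag}(H,-\tr H)$ and
\begin{equation}\label{5}
b=(\ell_\alpha-\bar s_\alpha)\vp^\alpha+s_\alpha\bar\vp^\alpha-\tau\vp^3
+(\ell_{\bar3}+\bar\tau)\bar\vp^3 .
\end{equation}
Let $m_1,m_2$ be the eigenvalues of $H$ and put
$$T=m_1+m_2,\qquad m_3=f-T,\qquad G=m_3I-H,\qquad G_\alpha=m_3-m_\alpha .$$
Formulas involving individual eigenvalues refer to a frame in which $H$ is diagonal.
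In such a frame $r_{11}=r_{22}=0$, $ar_{12}=m_2$ and $ar_{21}=-m_1$.

By (\ref{4}) and pair symmetry, $\rho$ has type $(1,1)$. The Bianchi identity gives
$\Ric(Z_k,\bar Z_l)=R_{j\bar j}(Z_k,\bar Z_l)-2\hat Q_{kl}$. Therefore
\begin{equation}\label{6}
\rho-\lambda\Omega=2iH_{\alpha\beta}\vp^\alpha\wedge\bar\vp^\beta+2m_3\Omega_3 .
\end{equation}
From (\ref{2}) and (\ref{6}) we get
\begin{equation}\label{7}
\partial\Omega=2ia\,\vp^1\wedge\vp^2\wedge\bar\vp^3,\qquad
i\partial\bar\partial\Omega=(\rho-\lambda\Omega)\wedge\Omega .
\end{equation}
The components of $\partial\rho=0$ are
\begin{gather}
D_3H=pG,\qquad Z_\alpha m_3=(G\bar s)_\alpha,\qquad D_1H_{2\beta}=D_2H_{1\beta},\label{8}\\
\lambda f=-2(m_1m_2+m_1m_3+m_2m_3),\quad\mbox{i.e.}\quad
(\lambda+2T)f=|H|^2+T^2.\label{9}
\end{gather}
Differentiating (\ref{9}) along $Z_3$ gives
\begin{equation}\label{10}
(\lambda+2T)f\ell_3=-2\tr(pG^2).
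\end{equation}
Where $m_1\ne m_2$ we have $DH_{12}=(m_1-m_2)\omega_{12}$. So by (\ref{8}) the off-diagonal
entries of $p$ contribute $-\Pi$ to $D_{\bar3}p_{11}$ and $\Pi$ to $D_{\bar3}p_{22}$, where
\begin{equation}\label{11}
\Pi=(G_2|p_{12}|^2+G_1|p_{21}|^2)/(m_1-m_2).
\end{equation}

\begin{lem}\label{lem0}
The following identities hold on $U$. Here ${\rm Herm}$ is the Hermitian part of a
matrix and $E_0=2(m_1^2-m_1m_2+m_2^2-f^2)/f$.
\begin{gather}
{\rm Herm}\big[(D_{\bar\beta}\ell_\alpha)-2D_{\bar3}p-(\ell_{\bar3}+2\bar\tau)p\big]
=2pp^*+2H+2H^2/f,\label{12}\\
\re(D_3\ell_{\bar3}+s_\alpha\ell_\alpha+2D_\alpha s_\alpha)=4|s|^2+E_0,\label{13}\\
\begin{aligned}
a(D_3s_1-D_{\bar1}\tau+2s_\beta p_{\beta1})&=-(f-m_2)(\ell_2-\bar s_2)-2T\bar s_2,\\
a(D_3s_2-D_{\bar2}\tau+2s_\beta p_{\beta2})&=(f-m_1)(\ell_1-\bar s_1)+2T\bar s_1,
\end{aligned}\label{14}\\
D_3\bar s_\alpha+3p_{\alpha\beta}\bar s_\beta=(D_\alpha-\bar s_\alpha)(\ell_3+\tau),\label{15}\\
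D_1\bar s_1=\bar s_1^2+2m_3p_{12}/\bar a,\qquad
D_2\bar s_2=\bar s_2^2-2m_3p_{21}/\bar a.\label{16}
\end{gather}
\end{lem}

\begin{proof}
By (\ref{2}) and (\ref{5}),
\begin{align*}
db(Z_\alpha,\bar Z_\beta)&=D_\alpha s_\beta+D_{\bar\beta}\bar s_\alpha-D_{\bar\beta}\ell_\alpha
+\tau\bar p_{\beta\alpha}+(\ell_{\bar3}+\bar\tau)p_{\alpha\beta},\\
db(Z_3,\bar Z_3)&=D_3(\ell_{\bar3}+\bar\tau)+D_{\bar3}\tau+s_\alpha\ell_\alpha-2|s|^2,\\
db(Z_3,\bar Z_\alpha)&=D_3s_\alpha+D_{\bar\alpha}\tau
+(r-\bar a\ep)_{\alpha\beta}(\ell_\beta-\bar s_\beta),\\
d\bar b(Z_3,Z_\alpha)&=D_3\bar s_\alpha+p_{\alpha\beta}\bar s_\beta
-(D_\alpha-\bar s_\alpha)(\ell_3+\tau).
\end{align*}
The curvature symmetries, (\ref{4}) and (\ref{6}) give $R_{3\bar3}(Z_3,Z_\alpha)=0$ and
\begin{align*}
R_{3\bar3}(Z_\alpha,\bar Z_\beta)&=D\psi_\beta(Z_\alpha,\bar Z_3)-(TI-H)_{\alpha\beta}\\
&=D_\alpha s_\beta-D_{\bar3}p_{\alpha\beta}+(m_1m_2/f-T)\delta_{\alpha\beta},\\
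R_{3\bar3}(Z_3,\bar Z_3)&=\lambda-2T-R_{3\bar3}(Z_\alpha,\bar Z_\alpha),\\
R_{3\bar3}(Z_3,\bar Z_\alpha)&=D\psi_\alpha(Z_3,\bar Z_3)
=D_3s_\alpha+s_\beta p_{\beta\alpha}-\bar s_\beta r_{\beta\alpha}.
\end{align*}
Substitute these in $db=2R_{3\bar3}-2\psi_\beta\wedge\bar\psi_\beta+i\rho=-d\bar b$ and eliminate
$\lambda$ by (\ref{9}). This gives (\ref{12})--(\ref{15}). Finally, pair symmetry and (\ref{4})
give
$$-ap_{12}=D\bar\psi_1(Z_3,Z_1)
=D_3\bar r_{11}+\bar r_{21}p_{12}-D_1\bar s_1+\bar s_1^2,$$
and $\bar aD_3\bar r_{11}=p_{12}G_2$ by (\ref{8}). This is the first formula in (\ref{16}). The
second follows by exchanging $Z_1$ and $Z_2$, which changes the sign of $a$.
\end{proof}

By (\ref{1}), $\dv(v_\alpha\bar Z_\alpha)=D_{\bar\alpha}v_\alpha-s_\alpha v_\alpha$ and
$\dv(v\bar Z_3)=D_{\bar3}v+\bar\tau v$. We shall also use the following fact.

\medskip\noindent
$(*)$ {\it If $X$ is a real vector field on $U$ with $|X|\le C\sqrt f$, and $\dv X$ does not
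change sign, then $\dv X=0$.}

\medskip\noindent
To see this, integrate against a cut-off function of $\sqrt f/\varepsilon$. Since
$\sqrt f=|\sigma|$ is Lipschitz, the error is $O({\rm vol}\{0<f<\varepsilon^2\})$, which tends to
zero.

\section{Proof of Theorem~\ref{th1} and Theorem~\ref{th2}}

We call a point of $U$ {\it generic} if $T(m_1-m_2)\det H\det G\ne0$ there. By
analyticity, either the generic points are dense in $U$ or one of the four factors
vanishes identically.

\begin{lem}\label{lem1}
At a generic point one of the following holds:

(a) $\ell_3=\tau=\det p=\tr(pH)=0$;

(b) $m_3=0$ and $\tau=-\ell_3$;

(c) $\lambda=0$ and $\tau=-2\ell_3$.
\end{lem}

\begin{proof}
The notation introduced in this proof is local to it.

{\it Step 1: complexification.} In holomorphic coordinates $z$ write
$\Omega=i\xi^j\wedge d\bar z^j$ and $\rho-\lambda\Omega=i\eta^j\wedge d\bar z^j$. Treat $z$ and
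$\bar z$ as independent variables and freeze $\bar z$ at the given point. Then $\xi$ and $\eta$
are holomorphic $\mathbb C^3$-valued $1$-forms, $\xi$ is a coframe, and
$d\eta=-\lambda\,d\xi$.

By (\ref{7}), $d\xi=\zeta\varpi$, where $\varpi$ is a $2$-form with kernel $Z_3$ and the vector
$\zeta$ is proportional to $\xi(Z_3)$. Normalize $\zeta=(\zeta^1,\zeta^2,1)$. Then $d\varpi=0$ and
$d\zeta\wedge\varpi=0$. So there are coordinates $(x^1,x^2,t)$ with
$\varpi=dx^1\wedge dx^2$, $\zeta=\zeta(x)$ and $\xi(\partial_t)=\zeta$. We have
$$\xi^3=dt+\beta,\qquad \eta^3=du+\beta',$$
where $u$ is a function and $\beta,\beta'$ are $1$-forms in $x$ alone. By (\ref{6}) the forms
$\theta^\alpha=\xi^\alpha-\zeta^\alpha\xi^3$ and $\chi^\alpha=\eta^\alpha-\zeta^\alpha\eta^3$ vanish
on $\partial_t$. They satisfy $d\theta^\alpha=\xi^3\wedge d\zeta^\alpha$ and
$d\chi^\alpha=\eta^3\wedge d\zeta^\alpha$. Hence, with $P=(d\zeta^1,d\zeta^2)$,
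$$\theta=\theta_0(x)+tP,\qquad \chi=\chi_0(x)+uP .$$

Regard these as $2\times2$ matrices and write $\det(\chi+k\theta)=\Delta+kE+k^2\delta$. For fixed
$x$, the coefficients $\delta(t)$, $E(t,u)$, $\Delta(u)$ are polynomials with $E_u=\delta_t$ and
$E_t=\Delta_u$. So there are polynomials $V,W$ in $(t,u)$ with
$$dV=\Delta\,dt+E\,du,\qquad dW=E\,dt+\delta\,du .$$
If $\partial_t=cZ_3$, then by (\ref{2}) and (\ref{6}) the matrices of $\theta,\chi,P$ in the frames
$\vp^\alpha,\bar\vp^\beta$ are $I,2H,cp$. Moreover $u_t=2m_3$. Thus
\begin{equation}\label{17}
E/\delta=2T,\quad \Delta/\delta=4\det H,\quad \delta_t/\delta=c\tau,\quad dW/dt=2f\delta .
\end{equation}
By genericity and (\ref{9}), none of $\Delta$, $E$, $E^2-4\delta\Delta$, $E+\lambda\delta$ and
$\det(\chi-u_t\theta)$ is zero.

The form $\vp^3$ is proportional to $\nu(\xi)=\xi^3+n_\alpha\theta^\alpha$, where
$\nu=(n_1,n_2,1-n_\alpha\zeta^\alpha)$. By (\ref{6}), $\nu(\eta)=u_t\nu(\xi)$, that is
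\begin{equation}\label{18}
n_\alpha(u_t\theta^\alpha-\chi^\alpha)=d_xu+\beta'-u_t\beta .
\end{equation}
The second equation in (\ref{7}) reads
\begin{equation}\label{19}
d\big(F\,\nu_i\,\nu(\xi+\varepsilon\eta)\big)=\ep_{ijk}\,\xi^j\wedge\eta^k
\end{equation}
for some function $F$. Here $\varepsilon$ is any constant with $1+\varepsilon u_t\not\equiv0$.

Use $x$ and $w=t+\varepsilon u$ as coordinates and denote $\partial_w$ by a dot. Put
$$\kappa=\nu(\xi+\varepsilon\eta)-dw
=\beta+\varepsilon\beta'+n_\alpha(\theta^\alpha+\varepsilon\chi^\alpha).$$
Wedging (\ref{19}) with $\xi^i$ gives $F=2\dot W$. Now insert $\partial_w$ in the
$\zeta$-component and in the first two components of (\ref{19}). We obtain
\begin{gather}
\partial_w(F\kappa)=d_xF-Fn_\beta P^\beta,\label{20}\\
F\,(d_xn_\alpha-\dot n_\alpha\kappa+n_\alpha n_\beta P^\beta)
=\ep_{\alpha\beta}(\dot u\,\theta^\beta+\dot t\,\chi^\beta).\label{21}
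\end{gather}

By (\ref{17}), equation (\ref{9}) integrates to
\begin{equation}\label{22}
V+\lambda W=e(x).
\end{equation}
Let $K$ be the algebraic closure of the field of meromorphic germs in $x$. Then (\ref{22}) is a
plane curve over $K$ of degree at most three. Let $\mathcal C$ be the normalization of the
component on which $(t,u)$ lies. By (\ref{18}) the $n_\alpha$ are rational functions on
$\mathcal C$. Derivations extend uniquely to algebraic extensions, so (\ref{20}) and (\ref{21})
hold for the Puiseux expansions at every point of $\mathcal C$. We may translate $t$ and $u$ by
elements of $K$, since this only changes $\beta,\beta',\theta_0,\chi_0$. The operator $d_x$
acts on the coefficients of a series in $w$ or $1/w$, so it does not lower the order.

\smallskip
{\it Step 2: the zeros of $dW$.} Call a point of the $(t,u)$-plane {\it exceptional} if
$\delta=E=\Delta=0$ there. An exceptional point on (\ref{22}) is a singular point. We prove two
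claims.

\smallskip
(I) {\it At a finite non-exceptional point of $\mathcal C$, the order of $dW$ is the
multiplicity of the branch minus one. In particular $dW\ne0$ there if the branch is smooth.}

Translate the point to the origin and take $\varepsilon$ generic. Then $\theta+\varepsilon\chi$ is
invertible at the point, and $\dot t,\dot u$ are bounded. We must show that $F\neq0$ there.
Suppose that $F$ has order $k>0$ in $w$, and let $j$ be the order of $\kappa$.

If $j\le0$, then $n$ has order at least $j$, and (\ref{20}) forces $j=-k$. But then
$F\dot n\kappa$ has order $-k-1$, while all other terms of (\ref{21}) have order at least $-k$.
So $j>0$ and $n$ is bounded. Now (\ref{20}) gives $j\ge1$, and (\ref{21}) shows that
$\dot u\theta+\dot t\chi=0$ at the point. Together with $F=2(\delta\dot u+E\dot t)=0$, this implies
$\chi_0=0$ or $\theta_0=0$.

If $\chi_0=0$, then (\ref{22}) is $u(u\delta_t+2\lambda\delta)=0$ with $u\not\equiv0$ and
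$\delta(0)\ne0$. This forces $\lambda=0$ and $E=u\delta_t\equiv0$, a contradiction. If $\theta_0=0$,
then (\ref{22}) is $t(2\Delta+\lambda t\Delta_u)=0$. So $\Delta(0)=0$ and the point is exceptional.
This proves (I).

\smallskip
(II) {\it Let $\det P\ne0$ and $\chi_0\ne0$. Suppose that at a point of $\mathcal C$ we have
$t=\infty$, $u=0$ and $F\sim t^{-k}$ with $k>0$, where $\varepsilon=0$. Then $k\ge4$.}

The right side of (\ref{21}) has a non-zero limit. Hence $n\sim t^j$ with $2j\ge k$. The leading
terms of (\ref{20}) then give $j=k-2$, and (II) follows.

\smallskip
{\it Step 3: $\mathcal C$ is a line $u=kt+k_0$.} The matrix $\chi-k\theta$ is constant on
$\mathcal C$. So $\Delta-kE+k^2\delta$ is a non-zero constant and no point is exceptional. By (I)
the polynomial $dW/dt=E+k\delta$ is constant, so $\tau=-\ell_3$ by (\ref{17}). By (\ref{22}),
$\Delta+kE$ is constant too, and therefore so is $3k^2\delta$. If $k=0$ we have (b). Otherwise
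$\delta$ and $\Delta$ are constant, which gives (a).

From now on $\mathcal C$ is not a line.

\smallskip
{\it Step 4: $\det P=0$.} Here $\delta_t$ and $\Delta_u$ are constants, not both zero, and
$\mathcal C$ is a smooth conic. The quadratic parts of $W$ and $V$ are
$\delta_ttu+\frac12\Delta_ut^2$ and $\Delta_utu+\frac12\delta_tu^2$. If $\delta_t\Delta_u\ne0$, they
have no common factor. If $\Delta_u=0$, then after a translation $W=\delta_ttu$ and
$V=\Delta t+\frac12\delta_tu^2$. The case $\delta_t=0$ is symmetric.

In each case, at a point at infinity one of $V,W$ has a pole of order at least that of $t$ and
of $u$. By (\ref{22}) the same is true of $W$. So $W:\mathcal C\to\mathbb P^1$ has degree at least
two, and by (I) it is ramified only over $\infty$. This is impossible.

\smallskip
In the remaining steps $\det P\ne0$. After translating and dividing by $\det P$,
\begin{gather*}
\delta=t^2-A,\qquad E=2(tu-B),\qquad \Delta=u^2-C,\\
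W=\delta u-2Bt,\qquad V=\Delta t-2Bu .
\end{gather*}
The constants $A,B,C$ are not all zero, since $E^2\ne4\delta\Delta$. If $B\ne0$ then
$\chi_0\ne0$. Recall that the orders of $dW$ on $\mathcal C$ add up to at least $-2$.

\smallskip
{\it Step 5: $\lambda=0$.} The curve is $t\Delta=2Bu+e$. Suppose first that $\Delta$ and $2Bu+e$
are coprime. Then the affine curve is smooth and
$$W=(2Bu+e)(eu+2BC)/\Delta^2-Au .$$
If $C\ne0$, then $dW$ has two triple poles and has order at most $2$ at $u=\infty$. By (I) it has
no other zeros, which is impossible. If $C=0$, then by (I) the polynomial $Au^4+4Beu+3e^2$ has no
roots. So $A=B=0$, which is excluded.

Otherwise $\mathcal C$ is $t(u+k)=2B\ne0$ with $k^2=C$, and $W=-kt^2-2AB/t+Ak$. If $Ak\ne0$, then
$W$ has three critical points. At most two of them have $\delta=0$, contrary to (I). If $k=0$,
then $F\sim t^{-2}$ at $t=\infty$, contrary to (II). So $A=0$, $\delta=t^2$ and $dW/dt=-2kt$. By
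(\ref{17}) this is (c).

\smallskip
{\it Step 6: $\lambda\ne0$.} Rescaling $t$ and $\theta$, we may take $\lambda=1$. The curve is
$$tu(t+u)-(C+2B)t-(A+2B)u=e .$$
It is symmetric under $(t,A,W)\leftrightarrow(u,C,V)$, and $dW=-dV$ on it.

Suppose that this cubic is irreducible. At its point at infinity with asymptote $t+u=0$, the order
of $dW$ is $-4$. At the point with asymptote $u=0$, the order is $-2$ if $C\ne0$. If $C=0$, then
$V=u(e+Au)/(t+u)$, so the order is $1$ when $Be\ne0$ and $2$ otherwise. The third point at
infinity is symmetric to the second.

There is at most one singular point, a node or a cusp. If it is not exceptional, it contributes at
most $1$ by (I). If it is an exceptional point $(t_0,u_0)$, then
$(A,B,C)=(t_0^2,t_0u_0,u_0^2)$, and irreducibility gives $t_0u_0\ne0$. The quadratic parts of $V$
and $W$ at this point then have no common factor, so it contributes at most $3$.

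Thus the sum of the orders is at most $-5$ if $AC\ne0$, and at most $-3$ if exactly one of $A,C$
is zero. Hence $A=C=0$, and then $Be\ne0$. But now $F\sim t^{-3}$ at the second point at infinity,
contrary to (II).

So the cubic is the union of the conic $\mathcal C$ and one of the three asymptotes, and $e=0$. If
this asymptote is $t+u=0$, then $A=C$ and $\mathcal C$ is $tu=k$ with $k=A+2B\ne0$. Here $E$ is a
non-zero constant, while $W=A(t-k/t)$ has critical points. This contradicts (I).

By symmetry it remains to consider the asymptote $t=0$. Then $A=-2B$, and $\mathcal C$ is
$u(t+u)=k$ with $k=C+2B\ne0$. We find
$$u^2\,dV/du=-3u^4+2Cu^2+Ck .$$
By (I) every non-zero root satisfies $u^2=C$, which forces $C=0$. Then $E=u(t-u)$ and
$\delta=t^2+tu+u^2$, so
$$\frac{(m_1-m_2)^2}{T^2}=\frac{E^2-4\delta\Delta}{E^2}=-3\Big(\frac{t+u}{t-u}\Big)^2,
\qquad \frac{du}{dt}=-\frac{u}{t+2u}.$$
Since $du/dt$ is a real constant multiple of $m_3$, the ratio $(t+u)/(t-u)$ is a real
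fractional linear function of $m_3$. At the given point $m_1,m_2,m_3$ are real and $m_1\ne m_2$.
This contradiction finishes the proof.
\end{proof}

\begin{lem}\label{lem2}
If $H\not\equiv0$, then $\lambda>0$ and $f|_U$ has a maximum point $x_0$ at which
\begin{equation}\label{23}
H\ne0,\qquad |H|^2+fT\le0 .
\end{equation}
In particular $T<0$, $m_\alpha<f<m_3$ and $G>0$ near $x_0$.
\end{lem}

\begin{proof}
We first exclude two situations.

Suppose that $\lambda=0$ and $\det H\equiv0$. By (\ref{9}), $(m_1,m_2,m_3)=(f,0,0)$, and by
(\ref{8}), $p_{11}=-\ell_3$. At a maximum of $f$, (\ref{11}) and (\ref{12}) give
$D_{\bar1}\ell_1+2D_{\bar3}\ell_3\ge4f$, which is absurd.

Suppose that $T\equiv0$. Then $\lambda f=2m_1^2$, so $\lambda>0$, and (\ref{8}) gives
\begin{equation}\label{24}
(2f-\lambda)\tau=\lambda\ell_3 .
\end{equation}
If $2f>\lambda$ at a maximum of $f$, then $G>0$ and $\tau=s=0$ there. Also $D_\alpha s_\alpha\le0$
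there, since $(G\bar s)_\alpha=f\ell_\alpha$. So (\ref{13}) gives $D_3\ell_{\bar3}\ge3\lambda-2f$,
and the trace of (\ref{12}) gives
$$D_{\bar\alpha}\ell_\alpha\ge2\lambda\,\frac{3\lambda-2f}{2f-\lambda}+2\lambda>0 .$$
This is again absurd. Hence $T\equiv0$ implies $2f\le\lambda$ on $U$.

We now claim that
\begin{equation}\label{25}
\re(\tau\ell_{\bar3})\le0\quad\mbox{on } U .
\end{equation}
If generic points are dense, this follows from Lemma~\ref{lem1}. If $T\equiv0$, it follows from
(\ref{24}), and if $m_1\equiv m_2$, from (\ref{9}) and (\ref{10}). If $m_2\equiv0$, then
$\lambda\ne0$, so $G_2=m_3\ne0$ by (\ref{9}). Hence $p_{22}=0$ and (\ref{10}) applies again. In the
remaining case $m_1=m_3\ne0$ on a dense set. There $Z_3m_1=0$ by (\ref{8}), and (\ref{9})
determines $m_2$ in terms of $m_1$, so $\ell_3=0$. This proves (\ref{25}).

Put $X=\re(\ell_\alpha\bar Z_\alpha-2\tau\bar Z_3)$. Then $X\ell\ge0$ by (\ref{25}), and the trace of
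(\ref{12}) is
\begin{equation}\label{26}
\dv X=2|p|^2+2(|H|^2+fT)/f+\re(\tau\ell_{\bar3}-s_\alpha\ell_\alpha).
\end{equation}
Suppose that $|H|^2+fT>0$ at all maximum points. Then $\dv X>0$ on $\{f\ge c\}\cap U$ for a regular
value $c$ close to the maximum. But the outward flux of $X$ is non-positive. So
$|H|^2+fT\le0$ at some maximum point $x_0$. If $H(x_0)\ne0$, then $T(x_0)<0$, and $\lambda>0$ by
(\ref{9}).

If $H(x_0)=0$, then $\lambda=0$ and $T\ge0$ on $U$. We have $\det G(x_0)\ne0$, and the cases
$T\equiv0$ and $\det H\equiv0$ are excluded above. If $m_1\equiv m_2$, then $H\equiv\frac23fI$ by
(\ref{9}), which is impossible. So generic points are dense. By Lemma~\ref{lem1} and analyticity,
$\tau\equiv-\ell_3$ or $\tau\equiv-2\ell_3$. Now (\ref{26}) shows that $\ell$ is a subsolution of a
linear elliptic equation. By the strong maximum principle it is constant. Then (\ref{26}) gives
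$H\equiv0$, a contradiction.
\end{proof}

\noindent{\it Proof of Theorem~\ref{th1}:}
Let $\lambda\le0$ and assume that $M$ is not K\"ahler. By Lemma~\ref{lem2}, $H\equiv0$. So
$\lambda=0$ by (\ref{9}), and $r=p=0$, $\bar s_\alpha=\ell_\alpha$ by (\ref{8}). By (\ref{12}),
$\dv\re(ff_\alpha\bar Z_\alpha)=f_\alpha f_{\bar\alpha}$. Hence $s=0$ by $(*)$.

Thus $\psi_\beta=0$, and the line $\mathbb CZ_3$ is $\nabla$-parallel on $U$. Since $g$ is analytic,
the universal cover splits as $\mathbb C\times Y$ with $Y$ Ricci-flat. By analyticity, $J$ is
standard on the first factor and preserves the second. By (\ref{1}) it is parallel along each
$\{z\}\times Y$ but varies with $z$. So $Y$ is hyper-K\"ahler and $J=i\oplus J_{h(z)}$ with $h$
non-constant. Integrability of $J$ means that $h$ is holomorphic. By the Cheeger--Gromoll theorem
$Y$ is flat or compact, so it is $\mathbb R^4$ or a $K3$-surface. \hfill$\Box$

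\medskip
From now on $\lambda>0$. Then $H$ has no zeros on $U$ by (\ref{9}), and we fix $x_0$ as in
Lemma~\ref{lem2}. The next two lemmas show that the $m_j$ are constant.

\begin{lem}\label{lem3}
If $m_2\equiv0$, then $m_1,m_3$ are constant and $\Omega'=\Omega_1-\Omega_2+\Omega_3$ is closed.
\end{lem}

\begin{proof}
By (\ref{9}), $2m_1m_3=-\lambda f$, so $1/m_1+1/m_3=-2/\lambda$. By Lemma~\ref{lem2}, $m_1<0<m_3$ on
$U$. From (\ref{8}) we get
$$p_{22}=0,\quad \omega_{12}(Z_2)=0,\quad \omega_{21}(Z_1)=-Z_2\log|m_1|,\quad
\bar s_2=Z_2\log m_3 .$$
Hence, by (\ref{11}) and (\ref{12}),
$$\dv\re(f_2\bar Z_2)=f\re D_{\bar2}\ell_2=2f(|p_{12}|^2+|p_{21}|^2)\,m_3/m_1\le0 .$$
By $(*)$, $p_{12}=p_{21}=0$. Applying $(*)$ to $\re(ff_2\bar Z_2)$ then gives $f_2=0$. So $Z_2$
annihilates $m_1$ and $m_3$, $\psi_2=0$, and $\omega_{12}$ is a combination of $\vp^1$ and
$\bar\vp^2$. By (\ref{2}), $2\,d\Omega_2=d\Omega$, that is $d\Omega'=0$.

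Suppose that $f$ is not constant. Since $D\vp^3(Z_1,Z_2)=T/\bar a\ne0$, the function $f_1$ cannot
vanish on an open set. So $\ell_1\bar s_1\ne0$ on a dense set. The second formula in (\ref{16})
reads $\omega_{21}(Z_2)\bar s_1=0$, and the off-diagonal part of (\ref{12}) reads
$\omega_{12}(Z_1)\ell_{\bar1}=0$. Hence $\omega_{12}=0$. By (\ref{1}) the complex structure $J'$ with
$(1,0)$-vectors $Z_1,\bar Z_2,Z_3$ is parallel. Passing to the universal cover, which is compact,
we extend $J'$ to the whole manifold by analyticity.

Put $v=\log|m_3/m_1|>0$. By (\ref{8}),
$$\tau=-\frac{v_3}{e^{2v}-1},\qquad s_1=\frac{e^{2v}v_{\bar1}}{e^{2v}-1}.$$
The first equation in (\ref{14}) now says that $\nabla^2w(Z_3,\bar Z_1)=0$, where
$w=\int_1^v(\coth t)^{3/2}dt$. By (\ref{1}), $\nabla^2w(X,Z_2)=0$ for $X=Z_1,\bar Z_2,Z_3$. So with
respect to $J'$ we have $i\partial\bar\partial w=k_1\Omega_1+k_3\Omega_3$ for some functions
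$k_1,k_3$. By (\ref{2}), any closed form of this shape satisfies $k_1m_3+k_3m_1=0$. Another such
form is
$$\Sigma=\rho+\lambda\Omega'=2(\lambda+m_1)\Omega_1+2(\lambda+m_3)\Omega_3 ,$$
whose coefficients are bounded and, by (\ref{9}), positive. Hence
$i\partial\bar\partial w=k\Sigma$. Since $dk\wedge\Sigma=0$, the function $k$ is constant.

Suppose that $U$ has a boundary point $x$. As $f\to0$ we have $v=O(\sqrt f)$, so
$w\le-cf^{-1/4}$ with $c>0$. Extended by $-\infty$ outside $U$, the function $w$ is therefore
quasi-plurisubharmonic for $J'$, and $w\le-c'\,{\rm dist}(\cdot,x)^{-1/2}$ near $x$. This
contradicts the finiteness of Lelong numbers. So $U$ is the whole manifold. Integrating the trace of
$i\partial\bar\partial w=k\Sigma$ gives $k=0$. Then $w$ is constant, a contradiction.
\end{proof}

\begin{lem}\label{lem4}
If $\det H\not\equiv0$, then $m_1,m_2,m_3$ are constant.
\end{lem}

\begin{proof}
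If $m_1\equiv m_2$, the last equation in (\ref{8}) gives $Z_\alpha m_1=0$. Since
$D\vp^3(Z_1,Z_2)\ne0$, the function $m_1$ is constant, and so is $f$ by (\ref{9}).

Otherwise generic points are dense, by Lemma~\ref{lem2}. We work near $x_0$, where only case (a)
of Lemma~\ref{lem1} can occur. So $p_{11}=p_{22}=0$, and we number the eigenvalues locally so that
$p_{21}=0$. By (\ref{8}), every real function $h$ of the $m_j$ has $h_3=0$. Then $d(dh)=0$ gives
\begin{equation}\label{27}
D_3h_\alpha=-p_{\alpha\beta}h_\beta,\quad aD_3h_{\bar1}=(f-m_2)h_2,\quad
aD_3h_{\bar2}=-(f-m_1)h_1 .
\end{equation}

{\it Case 1: $p\equiv0$.} Then $D_3H=0$. From (\ref{8}), (\ref{14}) and (\ref{27}) we get
$$\ell_1=c_1Z_1m_3,\quad \ell_2=c_2Z_2m_3,\qquad
c_\alpha=\frac2{f-m_\alpha}-\frac1{G_1}-\frac1{G_2}.$$
The real form $d\ell-c_2\,dm_3$ vanishes on $Z_2$, and its components satisfy (\ref{27}). So it
vanishes on $Z_1$ too. Since $c_1\ne c_2$, we get $Z_1m_3=0$, and by symmetry $Z_2m_3=0$. Thus $m_3$
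and $f$ are constant, and by (\ref{9}) so are $m_1,m_2$.

\smallskip
{\it Case 2: $p_{12}\ne0$ on a dense set.} We show that this cannot happen. Differentiate
$(G\bar s)_\alpha=Z_\alpha m_3$ along $Z_3$ and use (\ref{27}). This gives $D_3\bar s=0$, so $s_2=0$
by (\ref{15}). Hence $Z_2m_3=0$. Also $\omega_{21}(Z_3)=0$ by (\ref{8}), so (\ref{27}) gives
$D_3s_1=0$, and (\ref{14}) gives $\ell_2=0$. Thus $h_2=0$ for all $h$ as above. By (\ref{16}), $s_1$
does not vanish on any open set.

Put
$$y=m_2,\quad A=f-m_1=m_3+y,\quad \mu=m_1-m_2,\quad N=A^2-Ay+y^2 .$$
The last equation in (\ref{27}) is $a\,\omega_{12}(Z_3)h_{\bar1}=-Ah_1$. Choose the frame so that
$a>0$ and $s=s_1$ is real. Then $a\,\omega_{12}(Z_3)=-A$ and every $h_1$ is real. Denote the derivative
along $\re Z_1$ by a prime, and put $\Gamma=\omega_{12}(Z_2)$ and $Q=ap_{12}$. By (\ref{8}),
$$m_3'=G_1s,\qquad y'=\mu\Gamma,\qquad Q=-A\mu/G_2 .$$

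Equation (\ref{9}) reads $\lambda f=2N-2Af$, and the second equation in (\ref{14}) reads
$A\ell'=2s(Q-T)$. These give
\begin{equation}\label{28}
N\ell'=G_1^2s-\mu^2\Gamma,\qquad \ell'=\frac{2sf(\lambda+2y)}{AG_2}.
\end{equation}
In particular $\ell'\ne0$ on a dense set. Indeed, otherwise $y$ would be constant on an open set,
and then $s=0$ there.

By (\ref{11}), the $(2,2)$-entry of (\ref{12}) is
$$\Gamma\ell'=\frac2f\big(y^2+fy-AQ\big)=-\frac{(A+2y)(\lambda+2y)}{G_2}.$$
Comparing with (\ref{28}) we get
\begin{equation}\label{29}
s\Gamma=S,\qquad\mbox{where}\quad S=-A(A+2y)/(2f).
\end{equation}
Since $\re(D_1s_1+D_1\bar s_1)=2s'$ and $D_2s_2=s\Gamma$, equations (\ref{13}) and (\ref{16}) give
\begin{equation}\label{30}
4s'+2S+s\ell'=6s^2+E_0+4m_3Q/f .
\end{equation}
By (\ref{28}) we have $\Gamma=\kappa s$, and hence $\kappa s^2=S$, where
$$\mu^2\kappa=G_1^2-\frac{2Nf(\lambda+2y)}{AG_2}.$$

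Now approach $x_0$ along an analytic arc whose other points satisfy $p\ne0$, $\mu\ne0$ and
$d\ell\ne0$. Scale the metric so that $f(x_0)=1$. There are three possibilities.

{\it First, $s(x_0)\ne0$.} Since $\ell'(x_0)=0$, we have $\lambda+2y=0$ at $x_0$. By (\ref{9}) this
means $m_1=m_1^2+m_1m_2+m_2^2>0$. As $T<0$, it follows that $\mu>0$. So the frame is smooth at
$x_0$, and (\ref{28}) gives $s\Gamma>0$ and $\ell''=4\mu s\Gamma/(AG_2)>0$ there. This is impossible
at a maximum.

{\it Second, $s(x_0)=0$ and $\mu(x_0)\ne0$.} Then $S(x_0)=0$, so in the limit
$$A=-2y,\quad \mu=1+y,\quad G_1=-1-5y,\quad \mu^2\kappa=(2-y+y^2)/2,$$
with $y\neq0$. By (\ref{30}), $s'\to3y\mu$. Differentiate $\kappa s^2=S$, divide by $s$ and pass to
the limit. This gives $2\kappa s'=y(G_1+3\mu\kappa)$, that is $3\mu\kappa=G_1$. Hence
$13y^2+9y+8=0$, which has no real root.

{\it Third, $\mu(x_0)=0$.} By (\ref{23}), $-1\le y<0$ at $x_0$. So
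$\mu^2\kappa\to(A^3+4y^3)/A>0$. Then $S(x_0)\ge0$, which forces $y(x_0)=-1$. Put $y=-1+\varepsilon$
on the arc. Since $f=2N/(\lambda+2A)$, the relation $dm_3=\mu G_1(\mu^2\kappa)^{-1}dy$ is a smooth
differential equation for $m_3$ as a function of $y$. Hence, modulo $O(\varepsilon^2)$,
$$m_3=3,\quad f=1,\quad \mu=-2\varepsilon,\quad S=-3\varepsilon,\quad Q=\varepsilon,\quad E_0=0 .$$
The function $s^2=S/\kappa$ vanishes to order exactly three in $\varepsilon$. So
$$s'=\frac12\mu S\,\frac{d}{dy}\log s^2=9\varepsilon+O(\varepsilon^2).$$
Now (\ref{30}) reads $30\varepsilon=12\varepsilon+O(\varepsilon^2)$. Since $\mu\ne0$ on the arc,
$\varepsilon$ tends to zero through non-zero values. This is a contradiction.
\end{proof}

\noindent{\it Proof of Theorem~\ref{th2}:}
By Lemmas~\ref{lem3} and \ref{lem4} the $m_j$ are constant, so $U=M$. By Lemma~\ref{lem2}, $G>0$ and
$m_3>0$. Hence $s=0$ and $p=0$ by (\ref{8}) and (\ref{16}). Now (\ref{12}) gives $H^2+fH=0$. Thus
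$$(m_1,m_2,\lambda)=(-f,-f,10f)\qquad\mbox{or}\qquad(m_1,m_2,\lambda)=(-f,0,4f).$$
In both cases $\rho>0$ by (\ref{6}). So $M$ is Fano, and hence simply connected.

For the coframe $(e^1,e^2,e^3)=(\vp^1,\vp^2,\bar\vp^3)$, equations (\ref{2}) become
\begin{equation}\label{31}
De^1=\frac{m_1-f}{a}\,\bar e^2\wedge\bar e^3,\quad
De^2=\frac{m_2-f}{a}\,\bar e^3\wedge\bar e^1,\quad
De^3=\frac{T}{a}\,\bar e^1\wedge\bar e^2 .
\end{equation}
In the first case the three coefficients are equal. This means that $e^1,e^2,e^3$ is a unitary
coframe of a strict nearly K\"ahler structure with canonical connection $D$.

In the second case $(g,\Omega')$ is almost K\"ahler by Lemma~\ref{lem3}. By Sekigawa's theorem
\cite{S}, a compact almost K\"ahler Einstein manifold of non-negative scalar curvature is K\"ahler.
So $\omega_{12}=0$ and $D$ preserves all three coordinate lines. After replacing $e^1$ by
$e^1/\sqrt2$, the coefficients in (\ref{31}) are again equal, and we again get a strict nearly
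K\"ahler structure with canonical connection $D$.

Belgun and Moroianu \cite{BM} have proved that a complete strict nearly K\"ahler $6$-manifold whose
canonical connection has holonomy in $U(2)\times U(1)$ is $\mathbb{CP}^3=Sp(2)/Sp(1)U(1)$ or
$SU(3)/T^2$, with its homogeneous nearly K\"ahler structure. The metrics are Ziller's metric and the
normal metric, and the $D$-parallel subbundles are the invariant ones. Now $J$ is obtained by
changing the sign of the nearly K\"ahler almost complex structure on such a subbundle, so it is
invariant. The first case therefore gives (i) or (ii). In the second case there are three parallel
lines, so $M=SU(3)/T^2$. The metric $g$ is invariant and has the parallel K\"ahler form $\Omega'$.
This is (iii). \hfill$\Box$

\section{Examples}

All the manifolds in the theorems are known. We check that they are balanced and not K\"ahler.

The spaces $Sp(2)/Sp(1)U(1)$ and $SU(3)/T^2$ carry no non-zero invariant $1$-forms. So every
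invariant Hermitian structure on them is balanced. The metrics in Theorem~\ref{th2} are Einstein
(see \cite{Z} and \cite{B}), and they are compatible with every invariant complex structure. For a
given invariant $J$, the invariant K\"ahler--Einstein metric is unique up to scaling, and it is
none of those listed. Hence (i), (ii) and (iii) all occur.

For Theorem~\ref{th1}, let $C$ be a flat elliptic curve, $h$ a non-constant meromorphic function
on $C$, and $Y$ a flat $4$-torus or a hyper-K\"ahler $K3$-surface. Then $J=i\oplus J_h$ is integrable
on $C\times Y$, since it is pulled back from the twistor space of $Y$. The product metric is
Ricci-flat, and $J$ is not parallel. If $\Omega_w$ denotes the K\"ahler form of $J_w$, then
$\Omega^2=2\,\Omega_C\wedge\Omega_h+2\,{\rm vol}_Y$ is closed. So the metric is balanced. When $Y$ is
a torus, these are the examples of \cite{BSV}.

\end{document}
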